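\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}

\title[Trains of fronts and pulses in the FHN equation]{Global Dynamics and Large-Data Stability of Trains of Fronts and Pulses in the FitzHugh-Nagumo Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

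\begin{abstract}
We determine the evolution of all well-separated infinite trains of fronts or pulses near a stable, repelling heteroclinic loop or homoclinic orbit of a reaction-diffusion system, possibly with degenerate diffusion. The gaps are arbitrary above a fixed threshold, and the size of the admissible bounded perturbations does not depend on them. First, we prove that every such train persists for all time without collisions. Second, the positions of its interfaces obey the Hopf-Lax formula for Whitham's equation up to an error $O(\log t)$, through shocks of any strength. Finally, a train relaxes to a given large-period wave if and only if it has, uniformly, the same mean period. The results apply to the front-back loop and to the fast pulse of the FitzHugh-Nagumo equation. No comparison principle is available, and we use an exponentially weighted relative entropy in its place.
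\end{abstract}

\maketitle

\section{Introduction.}

Signals in an excitable medium travel as long, irregular sequences of excitations. The standard model for them is the FitzHugh-Nagumo (FHN) equation
\begin{equation}\label{FHN}
u_t=u_{xx}+u(1-u)(u-a)-w,\qquad w_t=\epsilon(u-\gamma w),
\end{equation}
with $0<a<\frac12$, $\gamma>0$ and $0<\epsilon\ll1$. In the frame $x+ct$, again called $x$, the vector $U=(u,w)^t$ satisfies a system
\begin{equation}\label{RD}
U_t=\cA U+g(U),\qquad \cA=D\partial_x^2-c\partial_x,
\end{equation}
with $D=\operatorname{diag}(1,0)$. We consider two classical regimes.
\begin{enumerate}
\item[(F1)] For $\gamma=9/((2-a)(1-2a))$, a front $q_1$ and a back $q_2$ travel with the same speed $c$ and form a heteroclinic loop. We put $m=2$.
\item[(F2)] For small $\gamma$, there is a fast pulse $q_1$ with speed $c$. We put $m=1$.
\end{enumerate}
In both cases $q_i$ connects a rest state $e_i$ at $-\infty$ to $e_{i+1}$ at $+\infty$, with indices taken modulo $m$. We call the $q_i$ \emph{interfaces}.

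For each small $v>0$, a periodic wave close to the loop drifts with velocity $v$ in the frame \eqref{RD}; see Theorem \ref{per}. We write $P_i(x-vt;v)$ for its translate which has a copy of $q_i$ at the origin, and $\La_i(v)$ for the distance from this interface to the preceding one. The function $\La_i$ is decreasing and grows like $\log(1/v)$ as $v\to0$. The period is $T(v)=\sum_{i=1}^m\La_i(v)$.

These waves are the evenly spaced members of a much larger family of states. We ask what happens when the interfaces are placed arbitrarily.

\medskip
\paragraph{\bf Notation} $C_{ub}$ is the space of bounded, uniformly continuous functions on $\R$ with the supremum norm. We write $A\lesssim B$ for $A\le CB$, and $A\simeq B$ if also $B\lesssim A$. The letters $C$ and $c'$ denote large and small positive constants.

A \emph{train} is an increasing sequence $X=(x_j)_{j\in\Z}$ with large \emph{gaps} $\ell_j=x_j-x_{j-1}$. Its \emph{local velocities} $v_j$ are defined by $\ell_j=\La_j(v_j)$, and we put $d_j=v_{j+1}-v_j$. The \emph{cell} $I_j$ is the interval $[x_j-\ell_j/2,\,x_j+\ell_{j+1}/2)$, and the glued profile is
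\[
\cQ[X](x)=q_j(x-x_j)\quad\text{for }x\in I_j .
\]
Finally, $X^v=(x_j^v)$ is the periodic train with $x_0^v=0$ and all $v_j=v$.

\subsection{Wave trains and kinematic theory}
Sandstede and Scheel \cite{SS} located the critical spectrum of large-period waves near a pulse. Li, Wang, Wu and Yu \cite{LWWY} did so near a heteroclinic loop, and proved that the resulting FHN waves are nonlinearly stable against small localized perturbations. Their work is our starting point.

For a fixed diffusively stable wave, nonlocalized perturbations and phase modulations are treated in \cite{SSSU,JNRZ,IS,dR}, and bounded perturbations of FHN waves in \cite{AdR1}. Alexopoulos and de Rijk \cite{AdR2} allow large bounded phases and pose the case of wavenumber offsets as an open question. Doelman, Sandstede, Scheel and Schneider \cite{DSSS} justify Whitham's equation on finite time intervals before shocks form, and construct weak shocks. The global results in this list concern wavenumbers close to a fixed one. Their smallness thresholds depend on the wave, whose phase diffusivity is exponentially small in the period.

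For irregular trains there is the \emph{kinematic theory} \cite{MR,EMS}. It postulates that each interface moves with the velocity of the periodic wave that has the same gap ahead of it, that is, $\dot x_j=v_j$. Reductions of this kind were proved by Ei \cite{Ei} for finitely many pulses, and by Zelik and Mielke \cite{ZM} for infinitely many pulses in parabolic systems. They are valid as long as the pulses stay apart. Whether infinitely many pulses do stay apart is a separate problem, because the corrections to $\dot x_j=v_j$ destroy its comparison principle and act for an infinite time. For kinks in scalar equations, where a comparison principle is available, see \cite{PRU}.

\subsection{Nonlinear stability for large data}
Given $\nu>0$, define for $k\le j$ and $t\ge0$
\begin{equation}\label{HL}
\begin{split}
S(k,j;t)&=\inf_{0<v\le8\nu}\Big(tv+\sum_{i=k+1}^j\La_i(v)\Big),\\
(\cH_tX)_j&=\sup_{k\le j}\big(x_k+S(k,j;t)\big).
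\end{split}
\end{equation}
If $j$ is regarded as a continuous variable, this is the Hopf-Lax formula for the viscosity solution of $\partial_tx=T^{-1}(m\,\partial_jx)$. That equation is Whitham's modulation equation in Lagrangian form. Our main result is the following.

\begin{theorem}\label{main}
Consider \eqref{FHN} in regime {\rm(F1)} or {\rm(F2)}, with $\epsilon$ small and fixed. There exist $\nu_*,\delta,\mu,C>0$ with the following property. Let $0<\nu\le\nu_*$, let $X^0$ be any train whose gaps satisfy $\ell^0_j\ge\La_j(\nu)$ for all $j$, and let $U_0\in C_{ub}$ satisfy
\[
\|U_0-\cQ[X^0]\|_\infty\le\delta .
\]
Then the mild solution of \eqref{RD} with $U(0)=U_0$ is global, and there is a $C^1$ family of trains $X(t)$ with $X(0)=X^0$ such that the following hold.
\begin{enumerate}[(i)]
\item \emph{No collisions.} For all $j$ and $t\ge0$,
\[
\ell_j(t)\ge\La_j(2\nu),\qquad \|U(t)-\cQ[X(t)]\|_\infty\le C(\delta e^{-\mu t}+\nu^{1/2}).
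\]
\item \emph{Whitham's equation.} For all $j$ and $t\ge0$,
\[
|x_j(t)-(\cH_tX^0)_j|\le C\log(2+\nu t).
\]
\item \emph{Basin of attraction.} Let $0<v\le\nu$. Then $\sup_j|\ell_j(t)-\La_j(v)|\to0$ as $t\to\infty$ if and only if
\begin{equation}\label{mean}
\lim_{n\to\infty}\ \sup_j\Big|\frac{x^0_{j+nm}-x^0_j}{n}-T(v)\Big|=0 .
\end{equation}
In that case also $\sup_j\|U(t)-P_j(\cdot-x_j(t);v)\|_{L^\infty(I_j(t))}\to0$. If $X^0-X^v$ is bounded, both suprema are $O(t^{-1/5})$.
\item \emph{Strong shocks.} Let $0<v_+<v_-\le\nu$ and $x_j^0=\max_\pm x_j^{v_\pm}$, so that two periodic trains are joined at $j=0$. Then, uniformly in $j$ as $t\to\infty$,
\[
x_j(t)=\max_\pm\,(x_j^{v_\pm}+v_\pm t)+O(\log t).
\]
Let $j_*=m(v_--v_+)/(T(v_+)-T(v_-))$ be the Rankine-Hugoniot speed. For each $\vartheta>0$, we have $\ell_j(t)=\La_j(v_\pm)+O(t^{-1/5})$ uniformly in the region $\pm(j-j_*t)\ge\vartheta t$.
\end{enumerate}
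\end{theorem}

The gaps have no upper bound, and neighboring gaps need not be comparable. In (iii), $X^0-X^v$ may be unbounded. In (iv), the ratio of the two wavelengths is arbitrary. The constant $\delta$ is the same for all periods. We know of no earlier all-time result that allows wavenumber variations of this size, including shocks, in a system without a comparison principle. Theorem \ref{gen} gives the same conclusions for general systems.

\begin{remark}\rm
The logarithm in (ii) is already present in the leading-order model $\dot x_j=e^{-\ell_j}$. That model has the solution $e^{x_j(t)}=\sum_{n\ge0}e^{x_{j-n}(0)}t^n/n!$, and Stirling's formula gives a correction $-\frac12\log t$ in a rarefaction fan. We do not prove a matching lower bound for \eqref{RD}, and we do not expect the exponent $1/5$ to be sharp. In (iv) we do not identify the profile inside the shock. In (F1) the front and the back must have exactly the same speed, whereas (F2) is an open parameter regime.
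\end{remark}

\subsection{Outline of paper and sketch of proofs}
Section \ref{general} treats general systems, and Section \ref{example} verifies the hypotheses for \eqref{FHN}. The appendices contain the construction of the periodic waves and a linear estimate.

\subsubsection{\bf Reduction}
We glue pieces of exact periodic waves rather than copies of the $q_i$. The residual then vanishes on periodic trains and is linear in the differences $d_j$. This gives $\dot x_j=v_j+r_j$, where $r$ is small compared with $d$ in a large class of weighted $L^2$ norms. Nothing else about $r$ is used.

\subsubsection{\bf Global analysis}
We compare $X(t)$ with a focusing solution $\bar X(t)$ of Whitham's equation through the sum $\sum_ke^{\la(x_k-\bar x_k)}$, which is a smoothed maximum. A relative entropy with the same weight shows that the logarithm of this sum changes by only $O(\log t)$. This gives (ii) as long as the gaps stay above a threshold. We then iterate the regularizing effect of the Hopf-Lax formula from large scales to small ones. This removes the dependence on $t$ and shows that the threshold is never reached.

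Several ingredients have known antecedents. The relative entropy method is due to Dafermos \cite{Daf} and DiPerna. The quartic term $Q_k$ below is a discrete relative of the one used by De Lellis, Otto and Westdickenberg \cite{DOW} to obtain the viscosity solution from a single entropy. Logarithmic rates for vanishing viscosity were proved by entropy estimates in \cite{CD}. The passage from large to small scales follows the philosophy of Avellaneda and Lin \cite{AL}. The last step uses a one-sided bound of Oleinik's type \cite{Ole}.

\section{General case: trains near a heteroclinic loop}\label{general}

\subsection{Hypotheses and existence of periodic solutions}
Consider \eqref{RD} with $D\ge0$ diagonal, $c\ne0$ and $g$ smooth. Let $q_i$, $i\in\Z/m\Z$, be nonconstant steady states connecting equilibria $e_i$ to $e_{i+1}$. We write the profile equation $DU''-(c-v)U'+g(U)=0$ as a first-order system
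\begin{equation}\label{ODE}
p'=F(p,v).
\end{equation}
Its equilibria, also denoted by $e_i$, do not depend on $v$. Let $h_i$ be the orbit at $v=0$ that corresponds to $q_i$.

\medskip\noindent{\bf Hypothesis (H1).} {\it Let $\mathcal L_i=\cA+g'(q_i)$. There are $\mu_0>0$ and functions $\phi_i$, with $\phi_i$ and $\phi_i'$ exponentially decaying, such that
\[
\|e^{t\mathcal L_i}Z-q_i'\langle\phi_i,Z\rangle_{L^2}\|_\infty\lesssim e^{-\mu_0t}\|Z\|_\infty,\qquad Z\in C_{ub},\ t\ge0.
\]}

\noindent{\bf Hypothesis (H2).} {\it Each matrix $F_p(e_i,0)$ has a simple eigenvalue $-\al_i<0$, and all its other eigenvalues have real parts of modulus greater than $\al_i$. The stable dimension is the same for all $i$. The bounded solutions of $\rho'=F_p(h_i,0)\rho$ are the multiples of $h_i'$.}

\medskip
By (H2), the equation $\psi'=-F_p(h_i,0)^*\psi$ has a bounded solution $\psi_i\neq0$, unique up to a factor, and the limits
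\[
\xi_i=\lim_{y\to\infty}e^{\al_iy}(h_{i-1}(y)-e_i),\qquad \omega_i=\lim_{y\to-\infty}e^{-\al_iy}\psi_i(y)
\]
exist. The last hypothesis says that each interface is repelled by the preceding one.

\medskip\noindent{\bf Hypothesis (H3).} {\it $M_i:=\int_\R\langle\psi_i,F_v(h_i,0)\rangle\,dy\ne0$ and $\mathsf a_i:=-\langle\omega_i,\xi_i\rangle/M_i>0$.}

\medskip
Put $\al=\min_i\al_i$. The existence of the periodic waves is classical \cite{Lin,SS,LWWY}. We need their derivatives with respect to $v$, so we prove the following version in Appendix \ref{appA}.

\begin{theorem}\label{per}
Assume {\rm(H2)} and {\rm(H3)}. For small $v>0$ there are periodic solutions $P_i(\cdot;v)$ of the profile equation and numbers $\La_i(v)$, smooth in $v$, with $P_i(y;v)=P_{i-1}(y+\La_i(v);v)$. As $v\to0$,
\begin{equation}\label{disp}
\La_i(v)-\al_i^{-1}\log(\mathsf a_i/v)\to0,\qquad \al_iv\La_i'(v)\to-1,\qquad \al_iv^2\La_i''(v)\to1 .
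\end{equation}
For $0\le k,l\le2$ and $-\La_i(v)/2\le y\le\La_{i+1}(v)/2$,
\begin{equation}\label{P1}
|(v\partial_v)^k\partial_y^l(P_i(y;v)-q_i(y))|\lesssim v^{1/2}.
\end{equation}
Moreover, for $R\ge1$,
\begin{equation}\label{P2}
\limsup_{v\to0}\|\partial_vP_i(\cdot;v)\|_{C^2([R,R+1])}\lesssim e^{-\al R/2}.
\end{equation}
\end{theorem}

\begin{theorem}\label{gen}
Under {\rm(H1)--(H3)}, all conclusions of Theorem \ref{main} hold for \eqref{RD}.
\end{theorem}

\subsection{Reduction to a lattice system}
Fix $\kappa_0\in(0,\al/5]$ such that $|\phi_i|+|\phi_i'|\lesssim e^{-\kappa_0|y|}$. Let $\chi$ be a smooth step from $0$ on $(-\infty,R]$ to $1$ on $[R+1,\infty)$, whose shape does not depend on $R$. For a train $X$ with all $v_j\le4\nu$, define
\[
\cU[X](x)=(1-\chi(y))P_j(y;v_j)+\chi(y)P_j(y;v_{j+1}),\qquad y=x-x_j,\quad x\in I_j.
\]
Since $P_j(x-x_j;v_{j+1})=P_{j+1}(x-x_{j+1};v_{j+1})$, this function is smooth across the cell boundaries. By \eqref{P1},
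\begin{equation}\label{UQ}
\|\cU[X]-\cQ[X]\|_\infty\lesssim\nu^{1/2}.
\end{equation}
The residual under the kinematic law $\dot x_j=v_j$ is
\[
\cF=\cA\cU+g(\cU)-\sum_jv_j\partial_{x_j}\cU.
\]

\begin{lemma}\label{ansatz}
Given $\eta'>0$, there is $R$ such that for all small $\nu$,
\[
|\partial_{x_j}\cU+q_j'(x-x_j)|\le\eta'e^{-\kappa_0|x-x_j|},\qquad |\cF|\le\eta'\sum_j|d_j|e^{-\kappa_0|x-x_j|}.
\]
\end{lemma}

\begin{proof}
We have $\partial_{x_j}\cU=-1_{I_j}\partial_x\cU+\Theta_j-\Theta_{j+1}$, where
\[
\Theta_j=\frac{1_{I_j}(1-\chi(x-x_j))\,\partial_vP_j(x-x_j;v_j)+1_{I_{j-1}}\chi(x-x_{j-1})\,\partial_vP_{j-1}(x-x_{j-1};v_j)}{\La_j'(v_j)} .
\]
The function $\Theta_j$ is supported in $[x_{j-1},x_j+R+1]$. By \eqref{disp} and \eqref{P1},
\[
|\Theta_j|\lesssim v_j^{1/2}=o(1)e^{-2\kappa_0\ell_j}\qquad(\nu\to0).
\]
Hence $|\Theta_j|+|\Theta_{j+1}|\le o(1)e^{-\kappa_0|x-x_j|}$. In the same way, \eqref{P1} gives $|\partial_x\cU-q_j'(y)|\le o(1)e^{-\kappa_0|y|}$ on $I_j$. Outside $I_j$ we use $|q_j'(y)|\lesssim e^{-\al|y|}$. This proves the first bound.

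On $I_j$ we have
\[
\cF=\big[\cA\cU+g(\cU)+v_j\partial_x\cU\big]-d_{j-1}\Theta_j-d_j\Theta_{j+1}.
\]
The last two terms obey the required bound. The bracket vanishes for $y\le R$. For $y\ge R+1$ it equals $-d_j\,\partial_yP_j(y;v_{j+1})$. For $R\le y\le R+1$ it is at most
\[
C\|P_j(\cdot;v_{j+1})-P_j(\cdot;v_j)\|_{C^2([R,R+1])}\le|d_j|\big(Ce^{-\al R/2}+o(1)\big)
\]
by \eqref{P2}. In both cases it is bounded by $|d_j|(Ce^{-\kappa_0R}+o(1))e^{-\kappa_0|y|}$. Choose $R$ large and then $\nu$ small.
\end{proof}

Given the solution $U$, we define $X(t)$ by $X(0)=X^0$ and
\begin{equation}\label{mod}
\dot x_j=v_j+r_j,\qquad r_j=-\langle\phi_j(\cdot-x_j),Z\rangle_{L^2},\qquad Z=U-\cU[X].
\end{equation}
This is a locally Lipschitz ODE in $X^0+\ell^\infty$. The solutions $U$ and $X$ continue as long as $Z$ is bounded and $\sup_jv_j\le4\nu$. In the mild sense,
\begin{equation}\label{Zeq}
\begin{gathered}
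Z_t=\cA Z+\mathcal B(t)Z+\cF,\\
\mathcal B(t)Y=\Big(\int_0^1g'(\cU+sZ)\,ds\Big)Y+\sum_j\partial_{x_j}\cU\,\langle\phi_j(\cdot-x_j),Y\rangle_{L^2}.
\end{gathered}
\end{equation}
The next lemma is proved in Appendix \ref{appB}.

\begin{lemma}\label{linear}
There are $\kappa\in(0,\kappa_0/8]$ and $\mu,\delta_1,C>0$, depending only on the loop, such that the following holds for all small $\eta'$ and $\nu$. Put $\|Y\|_y=\sup_xe^{-2\kappa|x-y|}|Y(x)|$. If $\|Z\|_\infty\le\delta_1$ and $\sup_jv_j\le4\nu$ on $[t_1,t]$, then for every $y\in\R$,
\[
\|Z(t)\|_y\le Ce^{-\mu(t-t_1)}\|Z(t_1)\|_y+C\int_{t_1}^te^{-\mu(t-s)}\|\cF(s)\|_y\,ds .
\]
\end{lemma}

We now isolate what the global analysis needs. It is stated in units in which $4\nu=1$.

\begin{definition}\label{adm}
A $C^1$ curve $X:[0,t^*]\to X(0)+\ell^\infty$ is \emph{$\eta$-admissible} if the following hold.
\begin{enumerate}
\item[(K1)] The functions $\La_j=\La_{j+m}\in C^2((0,2])$ satisfy $\La_j(2)\ge1/\eta$ and
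$|\al_jv\La_j'+1|+|\al_jv^2\La_j''-1|\le\eta$.
\item[(K2)] $\ell_j=\La_j(v_j)$ with $0<v_j\le1$, and $\dot x_j=v_j+r_j$ with $|r_j|\le\eta$.
\item[(K3)] Whenever $[t_1,t_2]\subset[0,t^*]$ and positive Lipschitz weights $G_j(t)$ satisfy $|\log(G_j/G_{j-1})|\le\kappa\ell_j$ and $|\partial_t\log G_j|\le1/\eta$, we have
\[
\int_{t_1}^{t_2}\sum_jG_jr_j^2\,dt\le\eta\int_{t_1}^{t_2}\sum_jG_jd_j^2\,dt+\eta\sum_jG_j(t_1).
\]
\end{enumerate}
\end{definition}

\begin{prop}\label{reduce}
Given $\eta>0$, there are $\nu_*,\delta>0$ such that the following holds for the data of Theorem \ref{main}. As long as $\sup_jv_j\le4\nu$, we have
\begin{equation}\label{Zb}
\|Z(t)\|_\infty\lesssim(\delta+\nu^{1/2})e^{-\mu t}+\eta'\int_0^te^{-\mu(t-s)}\sup_j|d_j(s)|\,ds .
\end{equation}
Up to the time $t_0=2\mu^{-1}\log(1/\nu)$ we have $v_j\le4\nu/3$ and $|x_j-x_j^0|\le1$. After $t_0$, and as long as $\sup_jv_j\le4\nu$, the train is $\eta$-admissible in the time variable $4\nu(t-t_0)$, with all velocities divided by $4\nu$.
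\end{prop}

\begin{proof}
Take the supremum over $y$ in Lemma \ref{linear}, and use \eqref{UQ} and Lemma \ref{ansatz}. This gives \eqref{Zb}. In particular, $\|Z\|_\infty$ never reaches $\delta_1$ if $\delta$ and $\nu_*$ are small. Since $|r_j|\lesssim\|Z\|_\infty$, we get $|x_j-x_j^0|\lesssim\delta+\nu^{1/2}$ for $t\le t_0$. By \eqref{disp}, this gives $v_j\le4\nu/3$ for $t\le t_0$.

For $t\ge t_0$ and $\nu\le\eta'$, we have $\|Z\|_\infty+|r_j|\lesssim\eta'\nu$. So (K1) and (K2) hold after rescaling if $\eta'$ and $\nu_*$ are small.

For (K3) we stay in the original units, where the condition on the weights is $|\partial_t\log G_j|\le4\nu/\eta\le\mu/4$. We have
\[
|r_j(t)|\lesssim\|Z(t)\|_{x_j(t)},\qquad \|\cF\|_y\le\eta'\sum_ke^{-2\kappa|y-x_k|}|d_k|,\qquad |\dot x_j|\le5\nu.
\]
Lemma \ref{linear} and the Cauchy-Schwarz inequality give, for $t\ge t_1\ge t_0$,
\[
r_j(t)^2\lesssim(\eta'\nu)^2e^{-\mu(t-t_1)}+\eta'^2\int_{t_1}^te^{-\mu(t-s)/2}\sum_ke^{-2\kappa|x_j(s)-x_k(s)|}d_k(s)^2\,ds .
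\]
The weights satisfy $G_j(t)\le G_k(s)e^{\kappa|x_j(s)-x_k(s)|+\mu(t-s)/4}$. Multiply by $G_j(t)$, sum over $j$ and integrate in $t$. After rescaling this is (K3), provided $C\eta'^2\le\eta$.
\end{proof}

\subsection{A weighted entropy estimate}
In this subsection and the next, $X$ is $\eta$-admissible with $\eta$ small, and the infimum in \eqref{HL} is over $0<v\le2$. Constants do not depend on $X$, $t^*$ or $\eta$ unless we say so.

The map $\cH_\tau$ preserves order. It commutes with maxima, with the addition of constants and with the index shift by $m$. In particular, it does not increase distances in $\ell^\infty$. We also have
\begin{equation}\label{Htriv}
x_j\le(\cH_\tau X)_j\le x_j+\tau,\qquad |(\cH_\tau X)_j-(\cH_{\tau'}X)_j|\le2|\tau-\tau'|.
\end{equation}
For $\tau\ge1$ and $k<j$, let $\sigma(k,j)$ be the unique minimizer in $S(k,j)=S(k,j;\tau)$. Put $\sigma(k,j)=0$ for $k\ge j$, and $\La_i(0)=\infty$.

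\begin{lemma}\label{action}
We have $0\le\sigma(k-1,j)-\sigma(k,j)\lesssim1/\tau$. This difference is $\simeq1/\tau$ if $k\le j$ and $\sigma(k-1,j)<2$. Moreover, for $k<l\le j$,
\begin{equation}\label{Sdiff}
\sum_{i=k+1}^l\La_i(\sigma(k,j))\le S(k,j)-S(l,j)\le\sum_{i=k+1}^l\La_i(\sigma(l,j)).
\end{equation}
\end{lemma}

\begin{proof}
To get \eqref{Sdiff}, test each infimum with the minimizer of the other.

Let $n=j-k\ge1$ and $G(v)=\sum_{i=k+1}^j|\La_i'(v)|$, so that $G\simeq n/v$ and $-G'\simeq n/v^2$. Write $\sigma=\sigma(k,j)$ and $\sigma'=\sigma(k-1,j)$. Clearly $\sigma\le\sigma'$. If $\sigma<2$, then
\[
G(\sigma)=\tau\le G(\sigma')+|\La_k'(\sigma')|,
\]
with equality if $\sigma'<2$. Thus $n(1/\sigma-1/\sigma')\lesssim1/\sigma'$, that is, $\sigma'-\sigma\lesssim\sigma/n\simeq1/\tau$. The reverse bound holds in the case of equality. For $k=j$ we use $\sigma(j-1,j)\simeq1/\tau$.
\end{proof}

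Fix an index $j_0$, times $0\le t_1\le t_2\le t^*$ and a focal time $t_f\ge t_2+1$. Put $\tau=t_f-t$ and
\[
b(t)=\frac1{1+t-t_1}+\frac1{\tau},\qquad \Gamma=\log(2+t_f-t_1).
\]
Then $\int_{t_1}^{t_2}b\,dt\lesssim\Gamma$ and $|(1/b)'|\le1$. For $k\le j_0$, define the reference train by
\[
\bar x_k=-S(k,j_0;\tau),\qquad \sigma_k=\sigma(k,j_0),\qquad \La_k(\bar v_k)=\bar\ell_k=\bar x_k-\bar x_{k-1}.
\]
Put $\bar v_k=0$ for $k>j_0$. We have $\dot{\bar x}_k=\sigma_k$, and $\sigma_k\le\bar v_k\le\sigma_{k-1}$ by \eqref{Sdiff}. Therefore
\begin{equation}\label{ref}
0\le\bar v_{k-1}-\bar v_k\lesssim b,\qquad |\bar v_k-\sigma_k|+|\dot{\bar\ell}_k|\lesssim b,\qquad |\dot{\bar v}_k|\lesssim b\,\bar v_k .
\end{equation}
For $\la>0$ and $k\le j_0$, set
\[
W_k=e^{\la(x_k-\bar x_k)},\qquad z_k=v_k-\bar v_k.
\]
Put $W_k=0$ for $k>j_0$. For $k\le j_0-C\tau$ we have $\bar v_k=2$ and $v_k\le1$, and hence
\begin{equation}\label{tail}
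W_{k-1}\le e^{-c'\la}W_k .
\end{equation}
So all sums below converge and may be differentiated term by term.

\begin{prop}\label{entropy}
There is $\la_0>0$ such that for each $\la\in(0,\la_0]$ there are $\eta_0,C>0$ with the following property. If $\eta\le\eta_0$, then
\[
\Big|\log\frac{\sum_kW_k(t_2)}{\sum_kW_k(t_1)}\Big|\le C\Gamma,\qquad \sum_kW_k(t_2)z_k(t_2)^2\le C\,\Gamma\,b(t_2)\sum_kW_k(t_2).
\]
\end{prop}

\begin{proof}
Relabel so that $j_0=0$, and take $\la_0\le\min\{\al/4,\kappa/2\}$. Constants may depend on $\la$. Define
\[
\beta_k=\bar v_k|\La_k'(\bar v_k)|\simeq1,\qquad N=\sum_{k\le0}\beta_kW_k,\qquad \widehat W_k=\sum_{j\le k}4^{j-k}W_j,\qquad \cR=\sum_k\widehat W_kr_k^2 .
\]
Then $\sum_k\widehat W_k\simeq\sum_kW_k\simeq N$. The envelope $\widehat W$ is needed because $W$ may drop too fast to be a weight in (K3).

\medskip
{\bf Step 1: elementary inequalities.} For $k\le0$, let
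\[
\Omega(s)=\Omega_k(s)=\exp\big(\la(x_k-\bar x_{k-1}-\La_k(s))\big),
\]
so that $\Omega(\bar v_k)=W_k$ and $\Omega(v_k)=W_{k-1}$. By (K1), $\Omega$ is increasing and concave, $\Omega(0^+)=0$, and $s\Omega'\simeq\Omega\simeq-s^2\Omega''$. Also $\Omega(s')\le2\Omega(s)$ for $s'\le3s$. Define
\begin{align*}
A_k&=\int_{\bar v_k}^{v_k}(\Omega(v_k)-\Omega(s))\,ds,\qquad B_k=\int_{\bar v_k}^{v_k}(\Omega(s)-\Omega(\bar v_k))\,ds,\\
Q_k&=\frac{z_k}2(B_k-A_k)=-\frac{z_k}2\int_{\bar v_k}^{v_k}(s-\bar v_k)(v_k-s)\Omega''(s)\,ds,\\
H_k&=\bar v_k\big(\Omega'(\bar v_k)z_k-\Omega(v_k)+\Omega(\bar v_k)\big)=\la\beta_kz_kW_k-\bar v_k(W_{k-1}-W_k).
\end{align*}
All four are nonnegative, and $A_k+B_k=z_k(W_{k-1}-W_k)$. Put
\[
s_k=\max\{v_k,\bar v_k\},\qquad \zeta_k=z_k^2/s_k,\qquad \widetilde W_k=\Omega(s_k)=\max\{W_{k-1},W_k\}\le4\widehat W_k.
\]
We claim that
\begin{equation}\label{elem}
A_k\simeq\widetilde W_k\zeta_k,\qquad B_k+H_k\lesssim\widetilde W_k\zeta_k,\qquad Q_k\gtrsim\widetilde W_k\zeta_k^2 .
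\end{equation}
Indeed, concavity gives $|W_{k-1}-W_k|\le\widetilde W_k|z_k|/s_k$, which bounds $A_k+B_k$. It also gives $A_k\ge\frac12z_k^2\Omega'(s_k)$. For $Q_k$, restrict the integral to $|z_k|/4\le s_k-s\le|z_k|/2$. For $H_k$, use Taylor's formula if $|z_k|\le s_k/2$, and the bound $H_k\lesssim\widetilde W_ks_k$ otherwise.

\medskip
{\bf Step 2: the main entropy.} Write $\dot x_k-\dot{\bar x}_k=z_k+\tilde r_k$. By \eqref{ref}, $\tilde r_k=r_k+O(b)$. Direct differentiation gives
\[
\dot A_k=\la(\dot x_k-\dot{\bar x}_{k-1})A_k-\la z_kW_{k-1}\dot\ell_k-(W_{k-1}-W_k)\dot{\bar v}_k .
\]
Insert $\dot\ell_k=z_k+\tilde r_k-z_{k-1}-\tilde r_{k-1}+\dot{\bar\ell}_k$ and $\dot{\bar v}_k=-\bar v_k\dot{\bar\ell}_k/\beta_k$. The terms containing $\dot{\bar\ell}_k$ add up to $-\dot{\bar\ell}_k(H_k/\beta_k+\la B_k)$. Since $A_k-z_kW_{k-1}=-B_k-z_kW_k$, we obtain
\[
\la^{-1}\dot A_k=-(z_k+\tilde r_k)(B_k+z_kW_k)+z_k(z_{k-1}+\tilde r_{k-1})W_{k-1}+O(b\widetilde W_k\zeta_k).
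\]
Now use $z_kB_k=Q_k+\frac12z_k^2(W_{k-1}-W_k)$. With the flux $J_k=(\frac12z_k^2+\tilde r_kz_k)W_k$, this becomes
\begin{align*}
\la^{-1}\dot A_k={}&J_{k-1}-J_k-Q_k-\tfrac12W_{k-1}(z_k-z_{k-1})^2\\
&+\tilde r_{k-1}W_{k-1}(z_k-z_{k-1})-\tilde r_kB_k+O(b\widetilde W_k\zeta_k).
\end{align*}
Sum over $k\le0$. The boundary term satisfies $-J_0\le\frac12\tilde r_0^2W_0$, and $z_k-z_{k-1}=d_{k-1}+O(b)$. Young's inequality and \eqref{elem} give
\begin{equation}\label{E1}
\frac d{dt}\sum_{k\le0}A_k\le-c'\sum_{k\le0}\big(\widetilde W_k\zeta_k^2+W_{k-1}d_{k-1}^2\big)+C(\cR+b^2N).
\end{equation}

\medskip
{\bf Step 3: an auxiliary entropy.} For all $k\in\Z$, put
\[
y_k=(v_k-2\bar v_k)_+,\qquad Y_k=\int_0^{v_k}(s-2\bar v_k)_+|\La_k'(s)|\,ds .
\]
Then $Y_k\lesssim y_k^2/v_k$, so $Y_k\lesssim y_k$ and $\bar v_kY_k\lesssim y_k^2$. For $k\le0$ we have $y_k\le2\zeta_k$.

By \eqref{ref}, $\dot Y_k\le-y_k\dot\ell_k+Cby_k$. Moreover, $v_k-v_{k-1}\ge y_k-y_{k-1}-Cb$ whenever $y_k>0$. Hence
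\[
\dot Y_k\le-\tfrac14y_k^2+\tfrac12y_{k-1}^2+C(r_k^2+r_{k-1}^2+b^2).
\]
Since $\widehat W_k=W_k+\frac14\widehat W_{k-1}$, it follows that
\[
\sum_k\widehat W_{k-1}\dot Y_k\le-\tfrac18\sum_k\widehat W_{k-1}y_k^2+\tfrac12\sum_kW_ky_k^2+C(\cR+b^2N).
\]
Next, let $j<k$ and $j\le0$. Then
\[
\dot W_j\le\la W_j(v_j+|r_j|)\le\la W_j\big(y_j+2\bar v_k+C(k-j)b+|r_j|\big),
\]
and therefore
\[
\dot W_jY_k\le C'\la W_j\big(y_k^2+y_j^2+(k-j)^2b^2+r_j^2\big).
\]
Here $C'$ does not depend on $\la$. Choose $\la_0$ with $C'\la_0\le1/16$. Then
\begin{equation}\label{E2}
\frac d{dt}\sum_k\widehat W_{k-1}Y_k\le-\tfrac1{16}\sum_k\widehat W_{k-1}y_k^2+C\sum_{k\le0}W_k\zeta_k^2+C(\cR+b^2N).
\end{equation}
For a small constant $c''>0$, set
\[
\cE=\sum_{k\le0}A_k+c''\sum_k\widehat W_{k-1}Y_k,\qquad
\cD=\sum_{k\le0}\big(\widetilde W_k\zeta_k^2+W_{k-1}d_{k-1}^2\big)+\sum_k\widehat W_{k-1}y_k^2 .
\]
By \eqref{E1}, \eqref{E2} and the Cauchy-Schwarz inequality,
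\begin{equation}\label{E3}
\dot\cE\le-c'\cD+C(\cR+b^2N),\qquad \cE\lesssim\min\{N,\sqrt{N\cD}\}.
\end{equation}

\medskip
{\bf Step 4: the dissipation controls all differences.} We claim that
\begin{equation}\label{E4}
\sum_k\widehat W_kd_k^2=\sum_{j\le k}4^{j-k}W_jd_k^2\lesssim\cD+b^2N .
\end{equation}
Note that $\sum_k\widehat W_k(y_k^2+y_{k+1}^2)\lesssim\cD$ and $|d_k|\le y_k+y_{k+1}+2\bar v_k$. For $k\ge0$ we have $\bar v_k\lesssim b$, which settles these terms.

Let $j\le k\le-1$. If $v_i\le3\bar v_i$ for all $j<i\le k$, then $W_j\le2^{k-j}W_k$ by Step 1. Such pairs $(j,k)$ contribute at most $C\sum_{k\le-1}W_kd_k^2$. Otherwise, let $i\in(j,k]$ be the first index with $v_i>3\bar v_i$. Then $W_j\le2^{i-1-j}W_{i-1}$ and $\bar v_k\le\bar v_i\le y_i$. Hence
\[
W_jd_k^2\lesssim W_j(y_k^2+y_{k+1}^2)+2^{i-j}W_{i-1}y_i^2 .
\]
For fixed $i$, the sum of $4^{j-k}2^{i-j}$ over $j<i\le k$ is bounded. This proves \eqref{E4}.

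\medskip
{\bf Step 5: closing the estimate.} By \eqref{ref}, $|\dot\beta_k|\lesssim b$ and
\[
\sum_{k\le0}\bar v_k(W_{k-1}-W_k)=\sum_{k\le0}(\bar v_{k+1}-\bar v_k)W_k=O(bN).
\]
The definition of $H_k$ then gives
\[
\dot N=\sum_{k\le0}H_k+O\Big(\sum_kW_k|r_k|+bN\Big).
\]
Put $(\mathsf e,\mathsf d,\mathsf r)=(\cE,\cD,\cR)/N$. Since $0\le H_k\lesssim\widetilde W_k\zeta_k$,
\begin{equation}\label{E5}
-C(\sqrt{\mathsf r}+b)\le\dot N/N\le C(\sqrt{\mathsf d}+\sqrt{\mathsf r}+b).
\end{equation}
Combining \eqref{E3} with the lower bound in \eqref{E5}, we get $\dot{\mathsf e}\le-c'\mathsf d+C(\mathsf r+b^2)$. Since $|(1/b)'|\le1$ and $\mathsf e\lesssim\sqrt{\mathsf d}$, Young's inequality gives
\[
\frac d{dt}\frac{\mathsf e}b\le-c'\frac{\mathsf d}b+C\frac{\mathsf r}b+Cb .
\]

The weights $G_k=\widehat W_k/(bN)$ satisfy $|\partial_t\log G_k|\le C$ and
\[
\tfrac14\le G_k/G_{k-1}\le\tfrac14+e^{\la\ell_k}.
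\]
Since $\la\le\kappa/2$ and $\ell_k\ge1/\eta$, they are allowed in (K3) when $\eta$ is small. With \eqref{E4}, this yields
\[
\int_{t_1}^{t_2}\frac{\mathsf r}b\,dt\lesssim\eta\int_{t_1}^{t_2}\frac{\mathsf d}b\,dt+\eta\Gamma .
\]
We have $\mathsf e(t_1)/b(t_1)\lesssim1$. For small $\eta$ we conclude that
\[
\frac{\mathsf e(t_2)}{b(t_2)}+\int_{t_1}^{t_2}\frac{\mathsf d+\mathsf r}b\,dt\lesssim\Gamma .
\]
The second assertion follows because $W_kz_k^2\lesssim A_k$. The first follows from \eqref{E5}, because $\sqrt{\mathsf d}+\sqrt{\mathsf r}\le(\mathsf d+\mathsf r)/b+b$.
\end{proof}

\begin{prop}\label{hopf}
There is $C_1$ such that for small $\eta$ and all $0\le t_1\le t_2\le t^*$,
\[
\|X(t_2)-\cH_{t_2-t_1}X(t_1)\|_{\ell^\infty}\le C_1\log(2+t_2-t_1).
\]
\end{prop}

\begin{proof}
Take $\la=\la_0$ and $t_f=t_2+1$. We have $\max_kW_k=\exp(\la(\cH_\tau X(t))_{j_0})$. By \eqref{tail}, $\max_kW_k\le\sum_kW_k\lesssim\tau\max_kW_k$. Now apply Proposition \ref{entropy} and \eqref{Htriv}.
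\end{proof}

\subsection{Uniform bounds on the gaps and relaxation}
We measure by how much a train fails to be denser, or more dilute, than $X^v$. Define
\[
\Delta^\pm(v;X)=\sup_{j\in\Z,\ n\ge0}\pm\big(x_{j+nm}-x_j-nT(v)\big)\in[0,\infty].
\]
By the order and shift properties of $\cH_\tau$,
\begin{equation}\label{keep}
\Delta^\pm(v;\cH_\tau X)\le\Delta^\pm(v;X).
\end{equation}

\begin{lemma}\label{reg}
There is $C_0$ with the following property. Let $0<p\le\frac12$ and $v,\,v\mp p\in(0,2]$. If $\Delta^\pm(v;X)\le K$ and $\tau\ge C_0(1+K)p^{-2}$, then $\Delta^\pm(v\mp p;\cH_\tau X)=0$.
\end{lemma}

\begin{proof}
Write $\hat X=\cH_\tau X$. The suprema in \eqref{HL} are attained, by \eqref{tail}. Choose an integer $n\simeq p\tau$ such that $\sigma(k,j)$ changes by at most $p/2$ when $k$ changes by $(n+1)m$. This is possible by Lemma \ref{action}. We use $S(k,j-m)=S(k+m,j)$ and $-T'\ge c'$ on $(0,2]$.

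Consider the sign $-$. Let $k$ be a maximizer for $\hat x_{j-m}$. By \eqref{Sdiff}, $\hat x_j-\hat x_{j-m}\ge T(\sigma(k,j))$. It suffices to show $\sigma(k,j)\le v+p$. If this fails, then $\sigma(k+nm,j-m)\ge v+p/2$. Maximality of $k$ and \eqref{Sdiff} give
\[
nT(v)-K\le x_{k+nm}-x_k\le nT(v+p/2).
\]
Hence $K\gtrsim p^2\tau$, which is impossible for large $C_0$.

Consider the sign $+$. Let $k$ be a maximizer for $\hat x_j$. If $\sigma(k,j)<v-3p/4$, decrease $n$ by a fixed factor so that $\sigma(k-nm,j)\le v-p/2$. Then
\[
nT(v)+K\ge x_k-x_{k-nm}\ge nT(v-p/2),
\]
which is again impossible. So $\sigma(k,j)\ge v-3p/4$. For large $C_0$, this gives $\sigma(k,j-m)\ge v-p>0$. By \eqref{Sdiff}, $\hat x_j-\hat x_{j-m}\le T(v-p)$.
\end{proof}

\begin{lemma}\label{iter}
Let $0<v\le1$ and $\Delta_0=\Delta^\pm(v;X(0))<\infty$. For $0<p\le v/2$,
\[
\sup_{0\le t\le t^*}\Delta^\pm(v\mp p;X(t))\lesssim(1+\Delta_0)/p.
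\]
If $X$ is admissible on every interval $[0,t^*]$, then
\[
\limsup_{t\to\infty}\Delta^\pm(v\mp p;X(t))\le C_2\log(2/p),
\]
where $C_2\ge2C_1$ does not depend on $v$ or $\Delta_0$.
\end{lemma}

\begin{proof}
Let $f(p)$ be the first supremum. By Proposition \ref{hopf} and \eqref{keep}, $f$ is bounded by $\Delta_0+2C_1\log(2+t^*)$. Thus $K=\sup_{p\le v/2}pf(p)$ is finite.

Fix $p\le v/4$ and let $\tau=C_0(2+f(p))p^{-2}$. For $t\ge\tau$, compare $X(t)$ with $\cH_\tau X(t-\tau)$ and use Lemma \ref{reg}. For $t<\tau$, compare it with $\cH_tX(0)$ and use \eqref{keep}. We obtain
\begin{equation}\label{rec}
f(2p)\le\Delta_0+2C_1\log\big(2+C_0(2+f(p))p^{-2}\big).
\end{equation}
Since $\log(2+s)\lesssim(1+s)^{1/3}$, it follows that $K\le\Delta_0+C(1+K)^{1/3}$. Hence $K\lesssim1+\Delta_0$.

Now let $f_\infty(p)$ be the limit superior. By the first part, $\sup_ppf_\infty(p)<\infty$. For $f_\infty$ only the case $t\ge\tau$ matters, so \eqref{rec} holds without $\Delta_0$. The same argument gives $f_\infty(p)\lesssim1/p$. Inserting this into \eqref{rec} gives the second claim.
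\end{proof}

\begin{prop}\label{nocoll}
If $\eta$ is small and $\sup_jv_j(0)\le\frac13$, then $\sup_jv_j(t)\le\frac12$ on $[0,t^*]$.
\end{prop}

\begin{proof}
Put $n_j=\al_j(v_j-v_{j-1})$. By (K1) and (K2), $\dot v_j=-v_jn_j+O(\eta)$. Consequently
\[
\dot n_j=-n_j^2-\al_jv_{j-1}(n_j-n_{j-1})+O(\eta).
\]
The maximum principle for bounded sequences, applied to these two equations, gives
\[
\sup_jv_j(t)\le\tfrac13+C\eta t,\qquad \sup_jn_j(t)\le1/t+C\sqrt\eta .
\]
The first bound proves the claim for $t\le\eta^{-1/2}$.

Suppose that $v_j(t)>\frac12$ at a later time. By the second bound, $v_i(t)\ge\frac9{20}$ for $j-c'\eta^{-1/2}\le i\le j$. Hence $\Delta^-(\frac25;X(t))\gtrsim\eta^{-1/2}$. On the other hand, $\Delta^-(\frac13;X(0))=0$, so Lemma \ref{iter} gives $\Delta^-(\frac25;X(t))\lesssim1$. This is a contradiction for small $\eta$.
\end{proof}

The last lemma converts control of positions into control of individual gaps.

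\begin{lemma}\label{local}
There is $C_3$ such that the following holds for small $\eta$. Let $0<v\le1$, $K\ge0$ and $1\le\varrho\le t\le t^*$. Suppose that for some $j$,
\[
|x_k(t)-x_j(t)-x_k^v+x_j^v|\le K+C_2\log\varrho\qquad\text{for }|k-j|\le C_3\varrho .
\]
Then $|v_j(t)-v|\le C(K,v)\varrho^{-1/5}$.
\end{lemma}

\begin{proof}
We may assume that $\varrho$ is large in terms of $v$. Apply Proposition \ref{entropy} with
\[
t_1=t-\varrho,\qquad t_2=t,\qquad t_f=t+\varrho,\qquad \la=\min\{\la_0,1/(20C_2)\}.
\]
By Lemma \ref{action}, we can choose $j_0\in[j,j+C\varrho]$ with $|\bar v_j(t)-v|\lesssim1/\varrho$. Take $C_3$ so large that $j_0\le j+C_3\varrho$ and \eqref{tail} holds for $k\le j-C_3\varrho/2$.

Until it reaches the value $2$, the sequence $\sigma_k$ increases in steps $\simeq1/\varrho$ as $k$ decreases. Since $-\La_i'\ge c'$, this gives
\[
\bar x_k-\bar x_j-x_k^v+x_j^v\ge c'(k-j)^2/\varrho-C(v),\qquad j-C_3\varrho\le k\le j_0 .
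\]
Together with the hypothesis and \eqref{tail}, it follows that
\[
\sum_kW_k(t)\le C(K,v)\,\varrho^{1/2+\la C_2}\,W_j(t).
\]
As $b(t)\le2/\varrho$, Proposition \ref{entropy} yields $z_j(t)^2\le C(K,v)\varrho^{-9/20}\log\varrho$.
\end{proof}

\subsection{Proof of Theorem \ref{gen}}
Fix $\eta$ so small that the results of the last two subsections hold. Then choose $\nu_*$ and $\delta$ by Proposition \ref{reduce}.

\emph{Parts} (i) \emph{and} (ii). Propositions \ref{reduce} and \ref{nocoll} show that $\sup_jv_j\le4\nu$ implies $\sup_jv_j\le2\nu$. By continuity and \eqref{Zb}, the solution is global and $\sup_jv_j\le2\nu$ for all time. Part (i) follows from \eqref{Zb} and \eqref{UQ}. Part (ii) follows from Proposition \ref{hopf} and \eqref{Htriv}, because $\|X(t)-X^0\|_{\ell^\infty}\le1$ for $t\le t_0$ and $\nu t_0\lesssim1$.

For the remaining parts we use the rescaled variables. The new initial train differs from $X^0$ by a bounded sequence, so it inherits \eqref{mean}.

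\emph{Part} (iii). Assume \eqref{mean}. Then $\Delta^\pm(v\mp p;X(0))<\infty$ for every small $p>0$. By Lemma \ref{iter},
\[
\limsup_{t\to\infty}\Delta^\pm(v\mp2p;X(t))\le C_2\log(2/p).
\]
One fixed choice of $p$ shows that the gaps are eventually bounded by a constant $C(v)$. Now take $p=1/\varrho$. For all large $t$, the hypothesis of Lemma \ref{local} holds for every $j$, with $K$ independent of $\varrho$. Letting $\varrho\to\infty$ gives $\sup_j|v_j(t)-v|\to0$.

Thus $\sup_j|d_j|\to0$, and $\|Z(t)\|_\infty\to0$ by \eqref{Zb}. The definition of $\cU$ gives the stated convergence of $U$.

Conversely, suppose that $\sup_j|\ell_j(t)-\La_j(v)|\le p$ at some time. Since $X(t)-X^0$ is bounded, the limit superior in \eqref{mean} is at most $mp$. This proves necessity.

To obtain the rate, we first observe that
\begin{equation}\label{Hper}
x_j^v+v\tau-C(v)\le(\cH_\tau X^v)_j\le x_j^v+v\tau .
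\end{equation}
For the upper bound, test the infimum with $v$. For the lower bound and large $\tau$, choose $k\ge j-C\tau$ with $|\sigma(k,j)-v|\lesssim1/\tau$. If $X^0-X^v$ is bounded, Proposition \ref{hopf} and \eqref{Hper} give
\[
|x_j(t)-x_j^v-vt|\le C_1\log(2+t)+K
\]
for some constant $K$. Lemma \ref{local} with $\varrho=t$, followed by \eqref{Zb}, gives the rate $t^{-1/5}$.

\emph{Part} (iv). Since $\cH_\tau$ commutes with maxima, Proposition \ref{hopf} and \eqref{Hper} give
\[
\big|x_j(t)-\max_\pm(x_j^{v_\pm}+v_\pm t)\big|\le C_1\log(2+t)+K.
\]
The two branches cross at $j=j_*t+O(1)$. In the region $\pm(j-j_*t)\ge\vartheta t$, apply Lemma \ref{local} with $v=v_\pm$ and with $\varrho$ a small multiple of $t$. \qed

\section{An example: the FitzHugh-Nagumo equation}\label{example}

By Theorem \ref{gen}, Theorem \ref{main} follows once (H1)--(H3) are checked for \eqref{FHN}. These hypotheses concern only the individual interfaces, and we take them from the literature.

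\subsection{Spectral properties and semigroup estimates}
Let $\epsilon$ be small. The spectrum of each $\mathcal L_i$ consists of a simple eigenvalue at $0$ and a set contained in a half-plane $\operatorname{Re}\la\le-\mu_1<0$. This was proved by Yanagida \cite{Yan89} in regime (F1), and by Jones \cite{Jon} and Yanagida \cite{Yan85} in regime (F2).

Ghazaryan, Latushkin and Schecter \cite{GLS} proved that, for partly parabolic systems such as \eqref{RD}, this spectral picture implies exponential decay of $e^{t\mathcal L_i}$ in $C_{ub}$ on the spectral complement of the kernel. The spectral projection onto the kernel is $q_i'\langle\phi_i,\cdot\rangle_{L^2}$, where $\phi_i$ is the normalized adjoint eigenfunction. It decays exponentially, together with its derivative. This is (H1). Simplicity of the eigenvalue also gives the last condition in (H2).

\subsection{Proof of Theorem \ref{main}}
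At each rest state, the traveling wave ODE has one positive and one negative eigenvalue of order one. Its third eigenvalue is negative and of order $\epsilon$. This completes (H2).

In regime (F1), Deng \cite{Deng} constructed the loop and showed that it is doubly twisted. Sandstede \cite{San} verified the nondegeneracy of the tails and computed the signs of the Melnikov integrals. These facts are collected in the proof of \cite[Theorem 3.1]{LWWY}. They state that $\psi_i$ can be normalized so that
\[
\Big\langle\omega_i,\lim_{y\to\infty}e^{\al_iy}h_{i-1}'(y)\Big\rangle>0,\qquad \int_\R\langle\psi_i,\partial_cF(h_i,0)\rangle\,dy<0 .
\]
The limit equals $-\al_i\xi_i$, and $\partial_vF=-\partial_cF$. Hence $\langle\omega_i,\xi_i\rangle<0<M_i$, which is (H3).

In regime (F2), the same nondegeneracy and sign conditions are established by Sandstede and Scheel \cite{SS}, in their proof that the long wave trains accompanying the fast pulse are spectrally stable; see also \cite{KSS}. Theorem \ref{gen} therefore applies in both regimes. \qed

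\appendix
\section{A boundary-value problem for the periodic waves}\label{appA}

We prove Theorem \ref{per} by Lin's method \cite{Lin}, carried out in weighted norms. For small $s>0$, define $L_i$ by $\mathsf a_ie^{-2\al_iL_i}=s$. Write $v=s\tilde v$ with $\frac12\le\tilde v\le2$.

We seek solutions $p_i=h_i+\rho_i$ of \eqref{ODE} on $[-L_i,L_{i+1}]$, with a possible jump at $0$, such that
\begin{gather}
\rho_i(0^\pm)\perp h_i'(0),\qquad \rho_i(0^+)-\rho_i(0^-)\in\R\psi_i(0),\label{A1}\\
p_i(-L_i)=\Phi_{\theta_i}(p_{i-1}(L_i);v).\label{A2}
\end{gather}
Here $\Phi$ is the flow of \eqref{ODE}, and the $\theta_i$ are small parameters. If all jumps vanish, the pieces form a periodic orbit with gaps $2L_i+\theta_i$.

\medskip
{\bf Step 1: the linear problem.} Consider
\[
\rho_i'=F_p(h_i,0)\rho_i+G_i,\qquad \rho_i(-L_i)-\rho_{i-1}(L_i)=D_i,
\]
together with \eqref{A1}. For large $L_i$ this problem has a unique solution, and $|\rho|_\infty\lesssim|D|+|G|_\infty$ uniformly in the $L_i$. This is the basic lemma of Lin's method; see \cite{Lin,San} or \cite[Appendix A]{LWWY}.

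Choose $\al_i^u>\al_i$ below the real parts of the unstable eigenvalues at $e_i$. The variational equation has exponential dichotomies on both half-lines. On the half-line where $h_i$ tends to $e_k$, the stable rate is $\al_k$ and the unstable rate is $\al_k^u$. The exact rate $\al_k$ is allowed because $-\al_k$ is simple and the coefficients converge exponentially \cite{Cop}. Define
\[
\varpi_i(y)=\begin{cases}se^{\al_i|y|},&-L_i\le y\le0,\\ se^{-\al y/2}+s^{1/2}e^{-\al^u_{i+1}(L_{i+1}-y)},&0<y\le L_{i+1}.\end{cases}
\]
Then $\varpi_i\lesssim s^{1/2}$ and $\varpi_i(0^\pm)\simeq s$. We claim that
\begin{equation}\label{A3}
|D_i|\le s^{1/2},\quad |G_i|\le se^{-\al|y|}+\frac{\varpi_i}{\log(1/s)}\quad\text{for all $i$}\quad\Longrightarrow\quad|\rho_i|\lesssim\varpi_i .
\end{equation}

First, $|\rho|_\infty\lesssim s^{1/2}$. By (H2) and \eqref{A1}, the values $\rho_i(0^\pm)$ are controlled by the unstable component of $\rho_i(0^+)$ and the stable component of $\rho_i(0^-)$. Variation of constants therefore gives
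\[
|\rho_i(0^\pm)|\lesssim s^{1/2}|\rho|_\infty+\int_{-L_i}^0e^{-\al_i|y|}|G_i|\,dy+\int_0^{L_{i+1}}e^{-\al^u_{i+1}y}|G_i|\,dy\lesssim s .
\]
On each half-interval, integrate the stable component from the left end and the unstable component from the right end. The boundary terms, and the terms produced by $se^{-\al|y|}$, are $O(\varpi_i)$. The dichotomy integrals of $\varpi_i$ are $O(\varpi_i\log(1/s))$. This proves \eqref{A3}.

\medskip
{\bf Step 2: the nonlinear problem.} We must take
\begin{align*}
G_i&=F(h_i+\rho_i,v)-F(h_i,0)-F_p(h_i,0)\rho_i,\\
D_i&=\Phi_{\theta_i}(h_{i-1}(L_i)+\rho_{i-1}(L_i);v)-\rho_{i-1}(L_i)-h_i(-L_i).
\end{align*}
Since $F(e_i,v)=0$, we have $|G_i|\lesssim se^{-\al|y|}+s|\rho_i|+|\rho_i|^2$. At $\rho=0$ we have $|D_i|\lesssim s^{1/2}$. The Lipschitz constant of $D_i$ with respect to $\rho$ is $O(|\theta_i|)$.

By \eqref{A3}, for small $|\theta|$ we obtain a uniform contraction in the norm $\max_i\sup|\rho_i|/\varpi_i$. It acts on a ball of any fixed large radius, once $s$ is small. The derivatives of this map with respect to $(\rho,\tilde v,\theta)$ are bounded uniformly in $s$, at every order. So the fixed point satisfies
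\begin{equation}\label{A4}
|\partial^k_{(\tilde v,\theta)}\rho_i|\le C_k\varpi_i,\qquad k\ge0 .
\end{equation}

\medskip
{\bf Step 3: the jumps.} The jump $\Xi_i=\langle\psi_i(0),\rho_i(0^+)-\rho_i(0^-)\rangle$ equals
\[
\langle\psi_i,\rho_i\rangle(L_{i+1})-\langle\psi_i,\rho_i\rangle(-L_i)-\int_{-L_i}^{L_{i+1}}\langle\psi_i,G_i\rangle\,dy .
\]
The first term is $o(s)$, because $\al^u_{i+1}>\al_{i+1}$. The integral is $vM_i+o(s)$, because $\int|\psi_i|\varpi_i^2\,dy\lesssim s^{3/2}\log(1/s)$.

For the middle term, note that $|G|_\infty+|\rho(0^\pm)|\lesssim s$. Hence the stable component of $\rho_{i-1}(L_i)$ is $O(s)$. The dichotomy projections converge to the spectral projections, and $\omega_i$ annihilates the unstable eigenspace. Thus $\langle\omega_i,\rho_{i-1}(L_i)\rangle=o(s^{1/2})$. Also $h_i(-L_i)-e_i=o(s^{1/2})$. So \eqref{A2} gives
\[
\langle\psi_i,\rho_i\rangle(-L_i)=\langle\omega_i,\xi_i\rangle e^{-\al_i(2L_i+\theta_i)}+o(s).
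\]
Altogether,
\[
\Xi_i/s\to M_i(e^{-\al_i\theta_i}-\tilde v)\qquad\text{uniformly as }s\to0.
\]
By \eqref{A4}, all derivatives of $\Xi_i/s$ are bounded. The convergence therefore holds in every $C^k$.

\medskip
{\bf Step 4: conclusion.} For $\tilde v$ near $1$, the implicit function theorem gives a unique small zero $\theta(\tilde v)$ of $\Xi$. Its components converge to $-\al_i^{-1}\log\tilde v$ in $C^2$. Put $\La_i(v)=2L_i+\theta_i(\tilde v)$.

The orbits constructed for nearby values of $s$ agree. Indeed, after being cut at the same points they solve the same problem and lie in a fixed ball, where the solution is unique. We thus obtain one smooth family, and \eqref{disp} follows.

Estimate \eqref{P1} follows from \eqref{A4}, the bound $\varpi_i\lesssim s^{1/2}$ and the ODE, which also extends the bound over the remaining intervals of length $o(1)$. Finally, $|\partial_vp_i|\lesssim\varpi_i/s$. For fixed $y>0$, this tends to $e^{-\al y/2}$ as $s\to0$, because $\al_{i+1}^u>\al_{i+1}$. Differentiating the ODE, and using $|F_v(p,v)|\lesssim|p-e_{i+1}|$, gives \eqref{P2}. \qed

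\section{Proof of the linear estimate}\label{appB}

We prove Lemma \ref{linear}. Let $\mathcal S(t,s)$ be the evolution operator of $Y_t=\cA Y+\mathcal B(t)Y$ on $C_{ub}$. For $0\le k\le\kappa_0/2$, put $\|Y\|_{y,k}=\sup_xe^{-k|x-y|}|Y(x)|$.

Each component of $e^{t\cA}$ is a translation or a translated heat semigroup. By Lemma \ref{ansatz}, $\mathcal B(t)$ is uniformly bounded in all these norms. Hence
\begin{equation}\label{B1}
\|\mathcal S(t,s)Y\|_{y,k}\le Ce^{C(t-s)}\|Y\|_{y,k}.
\end{equation}

Let $\Pi_i=q_i'\langle\phi_i,\cdot\rangle_{L^2}$. By (H1), the semigroup
\[
e^{t(\mathcal L_i-\Pi_i)}=e^{t\mathcal L_i}(1-\Pi_i)+e^{-t}\Pi_i
\]
decays exponentially on $C_{ub}$. Fix $t_*$ such that its norm at time $t_*$ is at most $\frac14$, for every $i$.

Given $s$ and $y$, choose $j$ with $y\in I_j(s)$. Let $\mathcal B_j$ be the operator $g'(q_j)-\Pi_j$, translated to $x_j(s)$. Let $L$ be the infimum of the gaps at time $s$. For $s\le t\le s+t_*$, we claim that
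\[
\|(\mathcal B(t)-\mathcal B_j)Y\|_{y,\kappa_0/2}\le o(1)\|Y\|_\infty\qquad\text{as }\delta_1,\eta',\nu\to0 .
\]
For $|x-y|>L/4$ the weight is small. For $|x-y|\le L/4$, all interfaces other than the $j$th are far from $x$, and $x_j$ has moved by only $O(\delta_1+\nu)$. The claim then follows from \eqref{UQ} and Lemma \ref{ansatz}.

Write $\mathcal S=\mathcal S(s+t_*,s)$. Duhamel's formula and \eqref{B1} give $|(\mathcal SY)(y)|\le(\frac14+o(1))\|Y\|_\infty$. So $\|\mathcal SY\|_\infty\le\frac13\|Y\|_\infty$ for small $\delta_1$, $\eta'$ and $\nu$.

Now split $Y$ with a continuous cutoff that equals $1$ for $|x-y|\le\varrho$ and vanishes for $|x-y|\ge\varrho+1$. Use the last bound on the near part, and \eqref{B1} with $k=\kappa_0/2$ on the far part. For $\kappa\le\kappa_0/8$ we get
\[
|(\mathcal SY)(y)|\le\big(\tfrac13e^{2\kappa(\varrho+1)}+Ce^{Ct_*}e^{-\kappa_0\varrho/4}\big)\|Y\|_y .
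\]
Choose $\varrho$ large and then $\kappa$ small, so that the factor is at most $\frac12$. Since $\|Y\|_y\le e^{2\kappa|y-y'|}\|Y\|_{y'}$, we obtain $\|\mathcal SY\|_{y'}\le\frac12\|Y\|_{y'}$ for every $y'$. Iteration, \eqref{B1} and Duhamel's formula for \eqref{Zeq} prove the lemma with $\mu=t_*^{-1}\log2$. \qed

\begin{thebibliography}{99}
\bibitem{AdR1} J. Alexopoulos and B. de Rijk, Nonlinear stability of periodic wave trains in the FitzHugh-Nagumo system against fully nonlocalized perturbations, arXiv:2409.17859.
\bibitem{AdR2} J. Alexopoulos and B. de Rijk, Nonlinear dynamics of reaction-diffusion wave trains under large and fully nonlocalized modulations, arXiv:2508.08637.
\bibitem{AL} M. Avellaneda and F.-H. Lin, Compactness methods in the theory of homogenization, Comm. Pure Appl. Math. 40 (1987).
\bibitem{CD} L.-P. Chaintron and S. Daudin, Optimal rate of convergence in the vanishing viscosity for uniformly convex Hamilton-Jacobi equations, arXiv:2506.13255.
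\bibitem{Cop} W. A. Coppel, Dichotomies in Stability Theory, Lecture Notes in Math. 629, Springer, 1978.
\bibitem{Daf} C. M. Dafermos, The second law of thermodynamics and stability, Arch. Rational Mech. Anal. 70 (1979).
\bibitem{DOW} C. De Lellis, F. Otto and M. Westdickenberg, Minimal entropy conditions for Burgers equation, Quart. Appl. Math. 62 (2004).
\bibitem{Deng} B. Deng, The existence of infinitely many traveling front and back waves in the FitzHugh-Nagumo equations, SIAM J. Math. Anal. 22 (1991).
\bibitem{dR} B. de Rijk, Nonlinear stability and asymptotic behavior of periodic wave trains in reaction-diffusion systems against $C_{\rm ub}$-perturbations, arXiv:2205.04272.
\bibitem{DSSS} A. Doelman, B. Sandstede, A. Scheel and G. Schneider, The dynamics of modulated wave trains, Mem. Amer. Math. Soc. 199 (2009).
\bibitem{Ei} S.-I. Ei, The motion of weakly interacting pulses in reaction-diffusion systems, J. Dynam. Differential Equations 14 (2002).
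\bibitem{EMS} C. Elphick, E. Meron and E. A. Spiegel, Patterns of propagating pulses, SIAM J. Appl. Math. 50 (1990).
\bibitem{GLS} A. Ghazaryan, Y. Latushkin and S. Schecter, Stability of traveling waves for degenerate systems of reaction diffusion equations, Indiana Univ. Math. J. 60 (2011).
\bibitem{IS} S. Iyer and B. Sandstede, Mixing in reaction-diffusion systems: large phase offsets, Arch. Ration. Mech. Anal. 233 (2019).
\bibitem{JNRZ} M. A. Johnson, P. Noble, L. M. Rodrigues and K. Zumbrun, Nonlocalized modulation of periodic reaction diffusion waves: the Whitham equation, Arch. Ration. Mech. Anal. 207 (2013).
\bibitem{Jon} C. K. R. T. Jones, Stability of the travelling wave solution of the FitzHugh-Nagumo system, Trans. Amer. Math. Soc. 286 (1984).
\bibitem{KSS} M. Krupa, B. Sandstede and P. Szmolyan, Fast and slow waves in the FitzHugh-Nagumo equation, J. Differential Equations 133 (1997).
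\bibitem{LWWY} J. Li, K. Wang, Q. Wu and Q. Yu, Nonlinear stability of large-period traveling waves bifurcating from the heteroclinic loop in the FitzHugh-Nagumo equation, arXiv:2503.21509.
\bibitem{Lin} X.-B. Lin, Using Melnikov's method to solve Silnikov's problems, Proc. Roy. Soc. Edinburgh Sect. A 116 (1990).
\bibitem{MR} R. N. Miller and J. Rinzel, The dependence of impulse propagation speed on firing frequency, dispersion, for the Hodgkin-Huxley model, Biophys. J. 34 (1981).
\bibitem{Ole} O. A. Oleinik, Discontinuous solutions of non-linear differential equations, Uspekhi Mat. Nauk 12 (1957).
\bibitem{PRU} A. Pauthier, J. D. M. Rademacher and D. Ulbrich, Weak and strong interaction of excitation kinks in scalar parabolic equations, J. Dynam. Differential Equations 35 (2023).
\bibitem{San} B. Sandstede, Stability of $N$-fronts bifurcating from a twisted heteroclinic loop and an application to the FitzHugh-Nagumo equation, SIAM J. Math. Anal. 29 (1998).
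\bibitem{SS} B. Sandstede and A. Scheel, On the stability of periodic travelling waves with large spatial period, J. Differential Equations 172 (2001).
\bibitem{SSSU} B. Sandstede, A. Scheel, G. Schneider and H. Uecker, Diffusive mixing of periodic wave trains in reaction-diffusion systems, J. Differential Equations 252 (2012).
\bibitem{Yan85} E. Yanagida, Stability of fast travelling pulse solutions of the FitzHugh-Nagumo equations, J. Math. Biol. 22 (1985).
\bibitem{Yan89} E. Yanagida, Stability of travelling front solutions of the FitzHugh-Nagumo equations, Math. Comput. Modelling 12 (1989).
\bibitem{ZM} S. Zelik and A. Mielke, Multi-pulse evolution and space-time chaos in dissipative systems, Mem. Amer. Math. Soc. 198 (2009).
\end{thebibliography}

\end{document}
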